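\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Diag}{\mathsf{Diag}}
\newcommand{\blFoam}{\mathsf{blFoam}}
\newcommand{\Foam}{\mathsf{Foam}}
\newcommand{\SSoe}{\widetilde{\mathsf{SSoe}}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dcup}{\mathrm{cup}}
\newcommand{\dcap}{\mathrm{cap}}
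\newcommand{\sq}[1]{\vcenter{\hbox{\begin{tikzpicture}[scale=.7,font=\scriptsize]
 #1 \draw[gray] (-1,-1) rectangle (1,1);\end{tikzpicture}}}}
\newcommand{\strips}{\fill[blue,opacity=.3] (-1,-1) rectangle (-.65,1)
 (.65,-1) rectangle (1,1);}
\newcommand{\joined}{\fill[blue,opacity=.3] (-1,-1)--(-.65,-1)
 .. controls (-.65,0) and (.65,0) .. (.65,-1)--(1,-1)--(1,1)--(.65,1)
 .. controls (.65,0) and (-.65,0) .. (-.65,1)--(-1,1)--cycle;}
\newcommand{\band}{\fill[red,opacity=.4] (-.2,-1) rectangle (.2,1);}
\newcommand{\stubs}{\fill[red,opacity=.4] (.2,-1) arc (0:180:.2)--cycle;
 \fill[red,opacity=.4] (.2,1) arc (0:-180:.2)--cycle;}

\title[Local relations for foams and Soergel bimodules]{Local relations for braid-like foams and singular Soergel bimodules over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a short list of local relations generates $\infty$-equivalence of braid-like foams and presents singular Soergel bimodules of type A, over any commutative ring. We determine the kernel of the $\gl_N$-evaluation for every $N$, and extend the presentation over $\ZZ$ to affine type A.
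\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Link homologies of type $\mathsf A$ are commonly written in one of two languages. Triply graded homology is built from Soergel bimodules \cite{Kh}, and its colored version from their singular analogues \cite{Wil}. The $\gl_N$-homologies are built from foams. Functors comparing the two were constructed by Mackaay--Vaz \cite{MV}, Wedrich \cite{Wed} and Robert--Wagner \cite{RW2}.

Ordinary Soergel bimodules have a presentation by planar diagrams, due to Elias--Khovanov \cite{EK} and Elias--Williamson \cite{EW}. In the singular case, Elias--Snyder--Williamson \cite{ESW} supplied diagrams and some relations, and Elias--Ko--Libedinsky--Patimo \cite{EKLP} found bases made of such diagrams. The dihedral case is settled in \cite{E1}. For finite and affine type $\mathsf A$, further relations appear in Elias--Losev \cite{EL}, which draws on unfinished work of Elias and Williamson. A complete presentation, and the integral form it should provide, are described as open in \cite{EKLP} and \cite[Section 1.3]{ET}.

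Queffelec and Rose \cite{QR1} defined a 2-category of foams by local relations modeled on categorified quantum groups. Over a field, their results combined with work of Webster identify its large $N$ limit with singular Bott--Samelson bimodules. This is recorded as folklore in \cite[Appendix A]{HRW}; see also \cite{Rec}.

Foams can also be compared through the $\gl_N$-evaluation of Robert and Wagner \cite{RW1}. Two combinations of foams are \emph{$N$-equivalent} if all their closures have equal evaluations, and \emph{$\infty$-equivalent} if this holds for every $N$. Khovanov, Robert and Wagner \cite{KRW} proved that, over $\QQ$, braid-like foams (\emph{bl-foams}) modulo $\infty$-equivalence form a 2-category equivalent to that of singular Bott--Samelson bimodules. We strengthen their theorem as follows. The relations mentioned are listed in Definition~\ref{dfn:relations}.

\begin{theo}
Let $R$ be any commutative ring.
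\begin{enumerate}
\item Morphisms of singular Bott--Samelson bimodules of type $\mathsf A$ over $R$ correspond bijectively to $R$-linear combinations of bl-foams modulo isotopy, dot migration, and the bubble, diabolo, digon, associativity and square relations. These relations generate $\infty$-equivalence.
\item For every $N$, $N$-equivalence of bl-foams is generated by the same relations together with the vanishing of facets of thickness greater than $N$.
\item Over $\ZZ$, the same relations present singular Bott--Samelson bimodules of affine type $\mathsf A$.
\end{enumerate}
\end{theo}

The precise statements are Theorems~\ref{thm:main}, \ref{thm:N} and \ref{thm:affine}. Theorem~\ref{thm:all} also describes the space of all $\gl_N$-foams between two braid-like webs, whether or not the foams are braid-like. We do not treat other Coxeter types, or the $q$-deformed affine realization of \cite{ET}.

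The relations themselves are not new. All but the last occur in \cite{ESW}, and the last is a case of the square decomposition of \cite{QR1,RW1}; compare \cite{E1,EL}. What we prove is their completeness. The central step shows that they reduce every closed diagram to a polynomial. It replaces the use of traces of categorified quantum groups in \cite{KRW}, and follows the idea of eliminating an extremal color from \cite{EK}. We also adapt the tree-like foams of \cite{RW2} and the annular reduction of \cite{QR2,KRW}. Both are reproved here, since we must know which relations they use.

Section~\ref{sec:foams} introduces the relations and checks that foams satisfy them. Section~\ref{sec:soergel} deals with bimodules, and Section~\ref{sec:2E} proves the 2-equivalence. Sections~\ref{sec:N} and \ref{sec:affine} treat finite $N$ and affine type.

\subsection*{Conventions}
We fix a nonzero commutative ring $R$ and a \emph{level} $k\geq1$. Variables have degree $2$. With the shifts of \cite{KRW}, all our relations are homogeneous and all functors preserve degrees. We therefore suppress shifts and formal direct sums, and $\Hom$ denotes 2-morphisms of all degrees. Vertical and horizontal compositions are written $\circ$ and $\cdot$. We do not take Karoubi completions.

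\section{Webs and foams}\label{sec:foams}

\subsection{Labels and webs}
Consider $k$ \emph{sheets} $1,\dots,k$, with a \emph{gap} $i$ between sheets $i$ and $i+1$. A \emph{label} is a subset $I$ of $S=\{1,\dots,k-1\}$. The gaps in $I$ are \emph{closed}; all others, including $0$ and $k$, are \emph{open}. Open gaps cut the sheets into \emph{blocks}, so a label is a composition of $k$. Let $\A_I\subseteq R[x_1,\dots,x_k]$ be the algebra of polynomials symmetric in each block.

Suppose that $J=I\sqcup\{i\}$ merges the blocks $\mathsf a\ni i$ and $\mathsf b\ni i+1$, of sizes $a$ and $b$. Put
\[
\mu=\prod_{r\in\mathsf a,\,s\in\mathsf b}(x_r-x_s),\qquad
\partial\colon\A_I\to\A_J,\quad
\partial f=\sum_{w\in\mathfrak S_{a+b}/\mathfrak S_a\times\mathfrak S_b}w(f/\mu).
\]
For a Young diagram $\lambda$ in the $a\times b$ rectangle, with transposed complement $\widehat\lambda$, put $\sigma_\lambda=s_\lambda(x_{\mathsf a})$ and $\sigma^*_\lambda=(-1)^{|\widehat\lambda|}s_{\widehat\lambda}(x_{\mathsf b})$. It is classical that these are two bases of $\A_I$ over $\A_J$, and that
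\begin{equation}\label{eq:cauchy}
\partial(\sigma_\lambda\sigma^*_\nu)=\delta_{\lambda\nu},\qquad
\sum_\lambda\sigma_\lambda(x_{\mathsf a})\sigma^*_\lambda(x_{\mathsf b})=\mu.
\end{equation}
In particular $\partial$ takes the value $1$.

A \emph{web} is a sequence $\Gamma=(I_0,\dots,I_r)$ of labels in which consecutive terms differ by one element. It encodes a well-presented bl-web of \cite{KRW}. Webs are composed by concatenation, and $1_I=(I)$. A web is \emph{descending} if its labels decrease, and \emph{closed} if $I_0=I_r$.

\subsection{Foams and their diagrams}
A bl-foam lies in a cube, transversely to the fibers of the projection onto one face. At a binding, the two thin facets project to one side and the thick facet to the other. Each fiber meets facets of total thickness $k$, and so carries a label. After putting the foam in general position, its projection is a diagram in the following sense.

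\begin{dfn}
A \emph{diagram} is a family $(U_i)_{i\in S}$ of compact subsurfaces of a square. The frontier of $U_i$ consists of disjoint embedded circles and arcs, the \emph{$i$-curves}, or curves of \emph{index} $i$. Arcs end vertically on the bottom and top sides, and curves of different indices are in general position. A region of the complement of the curves has the label $I=\{i:\text{the region lies in }U_i\}$, and may be decorated by elements of $\A_I$. We write $V_i$ for the closure of the complement of $U_i$.
\end{dfn}

Conversely, a diagram determines a bl-foam up to isotopy: take $k$ parallel squares and glue the $i$-th to the next one along $U_i$. An element of $\A_I$ stands for a linear combination of decorations of the facets.

A diagram is a 2-morphism from its bottom web to its top web. Up to planar isotopy, it is a composite of the following \emph{generators}, where $J=I\sqcup\{i\}$:
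\begin{itemize}
\item decorations $1_I\to1_I$;
\item the \emph{cup} $1_J\to(J,I,J)$ and the \emph{cap} $(J,I,J)\to1_J$;
\item the \emph{zip} $1_I\to(I,J,I)$ and the \emph{unzip} $(I,J,I)\to1_I$;
\item the \emph{descending crossing} between the two descending webs from a label $K$ to $K\setminus\{i,j\}$.
\end{itemize}
We write $\dcup(f)$ and $\dcap(f)$ when the region labeled $I$ carries $f$.

\subsection{Local relations}
Let $i,i+1\in S$, and let $I$ contain none of $i-1,i,i+1$. Then $I$ has consecutive blocks $\{i\}$, $\{i+1\}$ and $\mathsf c$, the last of some size $c\ge1$. Put
\[
W=(I\cup\{i+1\},\ I,\ I\cup\{i\},\ I,\ I\cup\{i+1\}).
\]
We need three endomorphisms of $W$, drawn with $U_i$ in red and $U_{i+1}$ in blue:
\[
\id_W=\sq{\strips\band}\ ,\qquad Q_+=\sq{\joined\band}\ ,\qquad
Q_-(f,g)=\sq{\joined\stubs\node at (0,-.53){$f$};\node at (0,.53){$g$};}\ .
\]
In $Q_+$, the two components of $U_{i+1}$ have been joined by a horizontal band, which crosses the vertical band $U_i$. In $Q_-(f,g)$, the middle of the vertical band has moreover been deleted, and $f$ and $g$ decorate the lower and upper regions labeled $I$.

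\begin{dfn}\label{dfn:relations}
The 2-category $\Diag$ has labels as objects and webs as 1-morphisms. Its 2-morphisms are $R$-linear combinations of diagrams, modulo the following relations, where $J=I\sqcup\{i\}$.
\begin{enumerate}
\item[(R0)] \emph{Isotopy and dot migration.} Diagrams are taken up to planar isotopy. Decorating a region is an $R$-algebra homomorphism, and elements of $\A_J$ pass through $i$-curves. If a gap $g$ is open throughout a disk, the curves and decorations on the sheets $\leq g$ may be isotoped there independently of those on the sheets $>g$. We call this isotopy of foams \emph{sliding}.
\item[(R1)] \emph{Bubble.} A disk labeled $I$ and decorated by $f$, inside a region labeled $J$, equals the decoration $\partial f$.
\item[(R2)] \emph{Diabolo.} An undecorated disk labeled $J$, inside a region labeled $I$, equals the decoration $\mu$.
\item[(R3)] \emph{Digon.} $\id_{(J,I,J)}=\sum_\lambda\dcup(\sigma^*_\lambda)\circ\dcap(\sigma_\lambda)$.
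\item[(R4)] \emph{Associativity.} Descending crossings satisfy the second and third Reidemeister moves between descending webs.
\item[(R5)] \emph{Square.} With $e_r$ and $h_r$ the elementary and complete symmetric polynomials,
\[
\id_W=Q_+-\sum_{r=0}^{c-1}(-1)^rQ_-\big(e_r(x_{\mathsf c}),\,h_{c-1-r}(x_i,x_{i+1})\big).
\]
\end{enumerate}
\end{dfn}

The moves in (R4) are the Coxeter relations of a symmetric group. Hence all composites of descending crossings between two given descending webs are equal. We denote this isomorphism by $\can$. Note also that an identity proved at a lower level remains valid on consecutive sheets separated from the others by open gaps. We use this without comment.

\subsection{$N$-equivalence}
An \emph{$N$-coloring} $\kappa$ of a foam gives each facet of thickness $a$ a set of $a$ \emph{pigments} from $\{1,\dots,N\}$. At a binding, the set on the thick facet must be the disjoint union of the other two. Webs and labels are colored in the same way. Let $P(\kappa)$ be the product of the decorations, with the variables of each facet replaced by the variables $X_p$ of its pigments.

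For a closed colored foam $H$, let $H_p$ be the surface formed by the facets containing $p$. Let $H_{pq}$ be the surface formed by those containing exactly one of $p$ and $q$. For $p<q$, each boundary circle of $H_p\cap H_q$ is positive or negative, according to the cyclic order of the three facets around it. Let $\theta^+_{pq}$ count the positive ones. The evaluation of \cite{RW1} is
\begin{equation}\label{eq:RW}
\tau_N(H)=\sum_\kappa(-1)^{\sum_p p\chi(H_p)/2+\sum_{p<q}\theta^+_{pq}}\,
\frac{P(\kappa)}{\prod_{p<q}(X_p-X_q)^{\chi(H_{pq})/2}}.
\end{equation}
For integral decorations it is a symmetric polynomial with integer coefficients \cite{RW1}. So it is defined over $R$, with values in $R_N=R[X_1,\dots,X_N]^{\mathfrak S_N}$. A combination $\sum\lambda_sF_s$ of foams with a common boundary is \emph{$N$-equivalent to zero} if $\sum\lambda_s\tau_N(F_s\cup G)=0$ for every foam $G$ closing them up. We write $\blFoam^N$ and $\blFoam$ for the 2-categories of $R$-linear combinations of bl-foams modulo $N$-equivalence and $\infty$-equivalence.

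For bl-foams, \eqref{eq:RW} has a local form. Let $F$ be a diagram with a coloring $\kappa$. For $p\neq q$, let $L_{pq}$ be the union of the bindings having $p$ on the lower-numbered thin facet and $q$ on the other thin facet. This is a 1-manifold. Project it to the square, round its corners, and orient it with the thick facet on its left. Let $\rot_{pq}$ be the signed number of times its tangent passes counterclockwise through the rightward direction. The \emph{weight} of $\kappa$ is
\[
P(\kappa)\prod_{p\neq q}(X_p-X_q)^{\rot_{pq}}\ \in\
\mathbb K_N:=R[X_1,\dots,X_N]\big[(X_p-X_q)^{-1}:p\neq q\big].
\]
Thus a zip contributes the value of $\mu$, a cap that of $\mu^{-1}$, and cups, unzips and descending crossings contribute $1$. Summing weights with the boundary coloring fixed gives a matrix $\langle F\rangle_N$, indexed by colorings of the top and bottom webs. It is compatible with both compositions.

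The projection orients all facets of a bl-foam coherently. So, for one of the two directions in which the sheets may be numbered, the positive bindings for $p<q$ are always those of $L_{qp}$. We use that direction; the choice only fixes signs.

\begin{lem}\label{lem:local}
For a fixed closing foam $G$, the evaluation $\tau_N(F\cup G)$ is a $\mathbb K_N$-linear function of $\langle F\rangle_N$.
\end{lem}
\begin{proof}
Fix a coloring of $G$, and let $F$ and its coloring vary compatibly with it. The surface $F_p$ covers the square, so it is a union of copies of the square determined by the boundary. Hence $\chi(H_p)$ is constant, where $H=F\cup G$. Next,
\[
\chi(H_{pq})=\chi(H_p)+\chi(H_q)-2\chi(H_p\cap H_q),\qquad
\chi(H_p\cap H_q)=\rot_{pq}+\rot_{qp}+\text{const}.
\]
The second equality holds because, going upwards, a zip adds a $0$-handle to $F_p\cap F_q$ and a cap adds a $1$-handle, whenever $p$ and $q$ lie on its two thin facets.

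Finally, $L_{qp}$ is an oriented 1-manifold embedded in the disks $F_p$. Two such 1-manifolds with the same boundary are related by isotopies, oriented saddles, births and deaths. Each of the last three moves changes both $\rot_{qp}$ and the number of circles of the closed-up 1-manifold by $\pm1$. Thus $\theta^+_{pq}\equiv\rot_{qp}+\text{const}\pmod 2$. It follows that the summand of \eqref{eq:RW} is a constant times the weight.
\end{proof}

Cut $Q_+$ at mid-height, and write $Q_+=\beta\circ\alpha$, where
\[
\alpha\colon W\to W^+,\qquad\beta\colon W^+\to W,\qquad
W^+=(I\cup\{i+1\},\,I\cup\{i,i+1\},\,I\cup\{i+1\}).
\]

\begin{lem}\label{lem:check}
The matrices $\langle\,\cdot\,\rangle_N$ satisfy \textup{(R0)--(R5)}. Moreover $\langle\alpha\circ\beta\rangle_N$ is the identity.
\end{lem}
\begin{proof}
The numbers $\rot_{pq}$ are invariant under regular homotopy, which gives (R0). Relation (R1) is the definition of $\partial$. In (R2), both sides give $\mu$ if the two blocks have disjoint sets of pigments, and $0$ otherwise. In (R3), color the lower digon by $(A,B)$ and the upper one by $(A',B')$. By \eqref{eq:cauchy}, the right side gives $\mu(X_A,X_{B'})/\mu(X_A,X_B)=\delta_{AA'}$. In (R4), all weights are $1$, and on both sides a coloring is determined by that of the smallest label.

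For (R5), identify pigments with their variables. Let $u$ and $u'$ color sheet $i$ on the left and right sides, and let $D$ color the block $\{i+1\}\cup\mathsf c$ on the left side. Let $y,z\in D\setminus\{u\}$ color sheet $i+1$ in the first label $I$ of the bottom and top webs respectively. Put $\varphi(t)=\prod_{d\in D\setminus\{y\}}(t-d)$. When $u\notin D$, the weights of $\alpha$ and $\beta$ are $\varphi(u')/\varphi(y)$ and $1$. When $u\in D$, these diagrams have no coloring.

If $u\ne u'$, then $y=z=u'$ and $u\notin D$. Here $\id_W$ and $Q_+$ have weight $1$, and $Q_-$ has no coloring. If $u=u'$, then $Q_+$ gives $\varphi(u)/\varphi(y)$, even when $u\in D$. Relation (R5) becomes
\[
\delta_{yz}=\frac{\varphi(u)}{\varphi(y)}-\frac{u-z}{\varphi(y)}\cdot\frac{\varphi(u)-\varphi(z)}{u-z},
\]
which is true. The matrix of $\alpha\circ\beta$ is diagonal. Its entries are $1$ for $u\neq u'$. For $u=u'$ they are $\sum_{y\in D}\prod_{d\in D\setminus\{y\}}\frac{u-d}{y-d}$, which is $1$ by Lagrange interpolation.
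\end{proof}

These two lemmas give 2-functors $\Diag\to\blFoam\to\blFoam^N$, which are surjective on 2-morphisms. We need one converse statement.

\begin{lem}\label{lem:disks}
If the decoration $f$ of $\id_{1_I}$ is $N$-equivalent to zero, then $f(\kappa)=0$ for every $N$-coloring $\kappa$ of $I$.
\end{lem}
\begin{proof}
Close the disks to nested spheres. Decorate the sphere of the block $\mathsf a$ by $\prod_{r\in\mathsf a}\prod_{q\notin\kappa(\mathsf a)}(x_r-X_q)$, which is a $\mathbb K_N$-linear combination of decorations. Only $\kappa$ contributes to \eqref{eq:RW}, and it contributes a unit of $\mathbb K_N$ times $f(\kappa)$.
\end{proof}

\section{Soergel bimodules}\label{sec:soergel}

\subsection{The representation 2-functor}
The \emph{singular Bott--Samelson bimodule} of $\Gamma=(I_0,\dots,I_r)$ is the $(\A_{I_0},\A_{I_r})$-bimodule
\[
\F(\Gamma)=\A_{I_0}\otimes_{\A_{I_0\cup I_1}}\A_{I_1}\otimes_{\A_{I_1\cup I_2}}\cdots\otimes_{\A_{I_{r-1}\cup I_r}}\A_{I_r}.
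\]
These bimodules and all bimodule maps form a 2-category $\SSoe$. Define $\Rep$ on generators as in \cite{ESW}. Decorations act by multiplication. The cup is the inclusion $\A_J\to\A_I$ and the cap is $\partial$. The unzip is the product $\A_I\otimes_{\A_J}\A_I\to\A_I$, and the zip sends $1$ to $\sum\sigma_\lambda\otimes\sigma^*_\lambda=\sum\sigma^*_\lambda\otimes\sigma_\lambda$. A descending crossing is the identity of the algebra of its smallest label.

\begin{prop}\label{prop:rep}
This defines a 2-functor $\Rep\colon\Diag\to\SSoe$. The map $\Rep(F)$ is determined by $\langle F\rangle_k$.
\end{prop}
\begin{proof}
Take $N=k$, and use only colorings in which every pigment occurs once in each fiber. Evaluating tensors gives a map $\ev$ from $\F(\Gamma)$ to $\mathbb K_k$-valued functions on such colorings of $\Gamma$.

The map $\ev$ is injective, by induction on the length of $\Gamma$. Appending a larger label changes neither the module nor the colorings. After appending a smaller label, an element has the form $m=\sum m_\lambda\otimes\sigma_\lambda$. By \eqref{eq:cauchy}, we recover $\ev(m_\lambda)$ by summing $\ev(m)\sigma^*_\lambda/\mu$ over the extensions of a coloring.

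For each generator, and hence for each composite $F$ of generators, we have $\ev\circ\Rep(F)=\langle F\rangle_k\circ\ev$. For the zip this is \eqref{eq:cauchy}, and for the others it is immediate. Lemma~\ref{lem:check} now gives the result.
\end{proof}

\subsection{Tree-like foams}
The next lemma is a version of \cite[Lemmas 3.30 and 3.32]{RW2} inside $\Diag$.

\begin{lem}\label{lem:tree}
Consider diagrams with a fixed boundary on which the label $S$ occurs. In $\Diag$, each of them is a linear combination of diagrams without closed curves. Moreover $\Rep$ is injective on their span.
\end{lem}
\begin{proof}
For each $I$, choose a descending web $T_I$ from $S$ to $I$. For webs $\Gamma$ from $S$ to $I$, we define right $\A_I$-linear maps $E_\Gamma\colon\F(\Gamma)\to\Hom(T_I,\Gamma)$. Put $E_{1_S}(f)=f$. If $\Gamma=\Gamma'(I',I)$, put
\begin{align*}
E_\Gamma(m\otimes f)&=\big(E_{\Gamma'}(m)\cdot\id_{(I',I)}\cdot f\big)\circ\can
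&&\text{if }I'\supset I,\\
E_\Gamma(m\otimes1)&=\big((E_{\Gamma'}(m)\circ\can)\cdot\id_{(I',I)}\big)\circ(\id_{T_I}\cdot\dcup)
&&\text{if }I'\subset I.
\end{align*}
These are well defined by dot migration, and $\Rep(E_\Gamma(m))(f)=mf$. Call $F\colon\Gamma_0\to\Gamma_1$ \emph{compatible} if
\begin{equation}\label{eq:tree}
F\circ E_{\Gamma_0}(m)=E_{\Gamma_1}(\Rep(F)m)\qquad\text{for all }m.
\end{equation}
Compatible morphisms are closed under linear combinations, vertical composition, and adding identity strands on the right. They include every $E_\Gamma(m)$ and every $\can$.

We claim that all diagrams are compatible. It suffices to treat $\id_\Gamma\cdot G$ for a generator $G\colon\Xi\to\Xi'$. The images of the maps $\Rep(E_\Gamma(m)\cdot\id_\Xi)$ span $\F(\Gamma\Xi)$. By the interchange law, we may therefore replace $\Gamma$ by any descending web with the same ends. For a decoration, a cup or a descending crossing, \eqref{eq:tree} then follows from the definition of $E$ and (R4). For a cap it is (R1).

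For a zip or an unzip, take $\Gamma=T_J(J,I)$. Then
\[
E_{\Gamma(I,J,I)}(f\otimes g)=\big(\id_{T_J}\cdot\dcup(f)\cdot\id_{(J,I)}\cdot g\big)\circ\can.
\]
Composing with the unzip and straightening gives $E_\Gamma(fg)$, as required. For the zip, apply (R3) to the digon $(J,I,J)$ in its target $T_J(J,I,J,I)$, and straighten the cap against the zip. This gives $\sum E_{\Gamma(I,J,I)}(\sigma^*_\lambda\otimes\sigma_\lambda)$. The claim is proved.

By bending the boundary, we may assume that the diagrams of the statement lie in $\Hom(1_S,\Gamma)$. Then \eqref{eq:tree} gives $F=E_\Gamma(\Rep(F)1)$. The diagrams on the right have no local maxima, hence no closed curves.
\end{proof}

\begin{rmk}
The foams $E_\Gamma(m)$ are tree-like. Formula \eqref{eq:tree} shows that, for $R=\QQ$, our $\Rep$ agrees with the 2-functor of \cite{RW2,KRW}, which is defined by stacking on tree-like foams.
\end{rmk}

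\subsection{Thin webs}
Say that a web $\Gamma$ \emph{reduces} to a family of webs if, in $\Diag$, $\id_\Gamma$ is a sum of morphisms factoring through members of the family. This relation is transitive and compatible with concatenation. Put $B_i=(\emptyset,\{i\},\emptyset)$. A \emph{word} is a concatenation of such webs.

\begin{lem}\label{lem:thin}
\begin{enumerate}
\item A web from $\emptyset$ to $\emptyset$ whose labels lie in $J$ reduces to words, by means of diagrams whose labels lie in $J$.
\item A word in $B_1,\dots,B_n$ reduces to words in $B_1,\dots,B_n$ containing $B_n$ at most once.
\end{enumerate}
\end{lem}
\begin{proof}
On the $c+2$ sheets involved in $W^+$, its middle label has all gaps closed. Lemma~\ref{lem:check}, Proposition~\ref{prop:rep} and Lemma~\ref{lem:tree} therefore give $\alpha\circ\beta=\id$ in $\Diag$. So $W^+$ reduces to $W$. The same holds with the order of the sheets reversed, since this only replaces each $X_p$ by $-X_p$ in the weights.

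(1) Let $B_K$ be a web ascending from $\emptyset$ to $K$ and then descending to $\emptyset$. By (R4) it is unique up to isomorphism. Since $\partial$ takes the value $1$, (R1) shows that $1_I$ reduces to a web descending to $\emptyset$ and ascending back. Inserting this at every label reduces a web to a concatenation of webs $B_K$, where each $K$ is one of its labels.

We treat $B_K$ by induction on $|K|$. If $K$ has no two consecutive elements, sliding shows that $B_K$ is isomorphic to a word. Otherwise choose $i,i+1\in K$ with $i-1\notin K$. We may assume that the middle of $B_K$ is $W^+$, with $I=K\setminus\{i,i+1\}$. Replacing it by $W$ gives a web whose labels are proper subsets of $K$.

(2) We use induction on $n$, and then on the number of letters $B_n$. Consider a subword $B_nZB_n$, with no $B_n$ in $Z$. We may assume that $Z$ contains $B_{n-1}$ at most once. Its other letters slide past $B_n$, leaving $B_nB_n$ or $B_nB_{n-1}B_n$. The first reduces to $B_n$ by (R3). The second reduces to $B_n$ and $B_{\{n-1,n\}}$ by (R5). Finally, $B_{\{n-1,n\}}$ reduces to $B_{n-1}B_nB_{n-1}$ by the reversed form of the first paragraph.
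\end{proof}

\section{2-equivalence}\label{sec:2E}

\subsection{Reduction to closed diagrams}

\begin{thm}\label{thm:main}
Over any commutative ring, the 2-functors
\[
\blFoam\longleftarrow\Diag\xrightarrow{\ \Rep\ }\SSoe
\]
are equivalences of 2-categories.
\end{thm}

The proof rests on two lemmas.

\begin{lem}\label{lem:annular}
Let $\Phi$ be an $R$-linear 2-functor defined on $\Diag$, or on its quotient by a 2-ideal. If $\Phi$ is bijective on $\End(1_I)$ for every $I$, it is bijective on all spaces of 2-morphisms.
\end{lem}

\begin{lem}\label{lem:closed}
In $\Diag$, every endomorphism of $1_I$ is a decoration by an element of $\A_I$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both 2-functors are essentially surjective on objects and 1-morphisms by construction. The bimodule endomorphisms of $\A_I$ are the multiplications by its elements. So Lemma~\ref{lem:closed} shows that $\End(1_I)=\A_I$ in $\Diag$, and that $\Rep$ is bijective on it. The 2-functor to $\blFoam$ is surjective on $\End(1_I)$. It is injective there by Lemma~\ref{lem:disks}, applied to a $k$-coloring by disjoint sets. Now apply Lemma~\ref{lem:annular}.
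\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:annular}]
Call a closed web $\Gamma$ based at $I$ \emph{good} if $\Phi$ is bijective on $\Hom(1_I,\Gamma)$. Bending a strand is composition with a unit or counit of adjunction, so it commutes with $\Phi$. It therefore suffices to prove that all closed webs are good. For the same reason, goodness is invariant under the rotation $\Gamma\Gamma'\mapsto\Gamma'\Gamma$. A web that reduces to good webs is good, because a retract of a bijection is a bijection.

For $K\subseteq\{n+1,\dots,k-1\}$, let $\mathcal W(n,K)$ consist of the words in $B_1,\dots,B_n$ containing $B_n$ at most once, with $K$ added to all labels. By (R1) and rotation we may base any closed web at $\emptyset$. It then reduces to $\mathcal W(k-1,\emptyset)$ by Lemma~\ref{lem:thin}. We show by induction on $n$ that all webs in $\mathcal W(n,K)$ are good, for all $K$. The case $n=0$ is the hypothesis.

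Let $n\geq1$. A word without $B_n$ reduces to $\mathcal W(n-1,K)$. For a word with one $B_n$, rotate that letter to the end and apply Lemma~\ref{lem:thin}(2) to the rest. After sliding and rotating, we are left with $ZB_n$ or $ZB_{n-1}B_n$, where $Z$ is a word in $B_1,\dots,B_{n-2}$. Put $K'=K\cup\{n\}$. Rotate the last step $(K',K)$ to the front and slide it past $Z$. We obtain
\[
Z'\,(K',K,K')\qquad\text{or}\qquad Z'\,W,
\]
where $Z'$ is $Z$ with $n$ added to its labels, and $W$ has $i=n-1$ and $I=K$. By (R3) and (R5), both reduce to $\mathcal W(n-1,K')$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:closed}}
We remove the curves in decreasing order of index. The main move takes a curve across a piece of $V_j$.

\begin{lem}\label{lem:move}
Let $j<n$. Let $\gamma\subseteq V_j$ be a segment of an $n$-curve that meets $j$-curves exactly at its two endpoints. Suppose that, in a disk neighborhood of $\gamma$, the gaps $j+1,\dots,n-1$ are closed and the only curve of index $>j$ is an arc extending $\gamma$. Then the diagram is a linear combination of diagrams that agree with it outside this neighborhood, have the same curves of index $>j$, and in which that arc lies in the interior of $U_j$.
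\end{lem}

Here the neighborhood is taken small enough that the arc meets no further $j$-curve.

\begin{proof}
For $j=1$, only Step 3 is needed.

\emph{Step 1: we may assume that gap $j-1$ is open at both ends of $\gamma$.}
Suppose it is closed at an endpoint $v$. Rotate the picture so that $v$ is a descending crossing, from $I\sqcup\{j,n\}$ on the left to $I$ on the right. In the region labeled $I$, insert a bubble of index $j-1$ decorated by some $f$ with $\partial f=1$. The crossing, together with the left side of the bubble, is a morphism $\can$ between descending webs of length three. By (R4), we may make the $(j-1)$-strand pass to the left of $v$ instead. Now $v$ lies inside the bubble.

\emph{Step 2: we may assume that the web along $\gamma$, on the sheets $1,\dots,j$, is an identity web or $B_{j-1}$.}
Gap $j-1$ is open at both ends of this web. By (R1) and Lemma~\ref{lem:thin} at level $j$, it reduces to webs $Y$ and $YB_{j-1}Y'$, with gap $j-1$ open throughout $Y$ and $Y'$. Insert this factorization of the identity in a thin strip beside $\gamma$. Since gap $j$ is open, we may slide it until its middle web lies along $\gamma$. Since gap $j-1$ is open along $Y$ and $Y'$, we may then slide these two webs off the ends of $\gamma$.

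\emph{Step 3: cutting $V_j$.}
Take parallel copies $\gamma'\subseteq U_n$ and $\gamma''\subseteq V_n$ of $\gamma$, extended slightly into $U_j$ at both ends. The web along each is a digon of index $j$, or a web $W$ with $i=j-1$. Apply (R3) or (R5) along $\gamma'$. In every resulting term, a band of $U_j$ runs along $\gamma'$.

Consider first a term coming from (R3), or a term $Q_-$. In the latter case, the band $U_{j-1}$ crossing $\gamma$ now ends before $\gamma'$, and we retract it through $\gamma$ by sliding. In both cases, $\gamma$ and one side of the new band bound a bigon in $V_j\cap U_n$ that meets no other curve. Its decorations migrate across $\gamma$ into $V_n$. The labels across the bigon form a descending web, running from $U_j\cap U_n$ to $V_j\cap V_n$. So (R4) removes the bigon and leaves the $n$-curve in $U_j$.

Consider now the term $Q_+$. Apply (R5) along $\gamma''$ as well. In every resulting term, the cores of the two new bands join up to a circle in $U_j$, bounding a disk $\DD$ around $\gamma$. This disk contains only curves of indices $j-1$, $j$ and $n$, and gap $j-2$ is open in it. Its boundary passes through the center of $Q_+$, where all the gaps $j-1,\dots,n$ are closed. Thus all curves in $\DD$ belong to a single block of the label at that point, and Lemma~\ref{lem:tree} applies to the sheets of that block. It replaces the contents of $\DD$ by diagrams without closed curves. Now $\partial\DD$ meets the $n$-curve twice and meets no other curve of index $\geq j$. Hence, in each new diagram, the only curve of index $\geq j$ in $\DD$ is a single $n$-arc, and $\DD\subseteq U_j$. A planar isotopy returns this arc to its original position.
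\end{proof}

\begin{prop}\label{prop:eliminate}
Let $\DD$ be a disk in a diagram. Suppose that $\DD$ meets no curve of index $>n$, and that $\partial\DD$ meets no $n$-curve. Then the contents of $\DD$ are equal in $\Diag$ to a linear combination of diagrams with no curve of index $\geq n$.
\end{prop}
\begin{proof}
We use induction on $n$. It suffices to remove an innermost $n$-circle $C$ without creating curves of index $\geq n$. Let $\DD'$ be the closed disk it bounds. Consider the condition
\[
(*_j)\qquad\text{the gaps $j+1,\dots,n-1$ are closed in a neighborhood of $\DD'$.}
\]
It holds trivially for $j=n-1$.

Assume $(*_j)$ with $j\geq1$. If $C$ meets $j$-curves, apply Lemma~\ref{lem:move} to each arc of $C\cap V_j$. We may thus assume that $C$ meets no $j$-curve. Apply the proposition for the index $j<n$ to a disk slightly smaller than $\DD'$. In each resulting term, gap $j$ is either closed or open throughout a neighborhood of $\DD'$. If it is closed, $(*_{j-1})$ holds and we continue. If it is open, we slide $C$, together with the decorations inside it on the sheets $>j$, down to a small circle that meets and encloses no other curve.

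Under $(*_0)$, the circle $C$ also meets and encloses no other curve. In either case (R1), or (R2) with dot migration, replaces it by a decoration.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closed}]
Apply Proposition~\ref{prop:eliminate} to the whole square, for $n=k-1,\dots,1$ in turn.
\end{proof}

\section{Finite $N$}\label{sec:N}

Fix $N\geq1$. We identify $\Lambda^aR[t]$ with the symmetric polynomials in $a$ variables by
\begin{equation}\label{eq:wedge}
v_1\wedge\dots\wedge v_a\longmapsto\det(v_r(x_s))\Big/\prod_{r<s}(x_r-x_s).
\end{equation}
If $I$ has blocks of sizes $k_1,\dots,k_m$, this gives $\A_I=\bigotimes_l\Lambda^{k_l}R[t]$. By Laplace expansion, $\partial$ becomes the product $\Lambda^a\otimes\Lambda^b\to\Lambda^{a+b}$, and multiplication by $\mu$ becomes the coproduct.

\subsection{Braid-like foams}
Let $\mathcal J_N$ be the 2-ideal of $\Diag\simeq\SSoe$ spanned by the diagrams in which some label has a block of size greater than $N$.

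\begin{thm}\label{thm:N}
Over any commutative ring, $\blFoam^N\simeq\SSoe/\mathcal J_N$. In particular, $N$-equivalence and $\infty$-equivalence agree at level $k$ if and only if $N\geq k$.
\end{thm}

For $T\subseteq\{1,\dots,k\}$, let $\Delta_T$ be the Vandermonde determinant of the variables $x_r$, $r\in T$. The first lemma below is due to Kleitman and Lov\'asz \cite{Lov}. We recall the argument, to make clear that it works in every characteristic.

\begin{lem}\label{lem:KL}
If $f\in R[x_1,\dots,x_k]$ vanishes under every substitution of the $x_r$ by variables among $X_1,\dots,X_N$, then $f$ lies in the ideal generated by the $\Delta_T$ with $|T|=N+1$.
\end{lem}
\begin{proof}
Use induction on $k$, allowing the trivial cases $k=0$ and $N=0$. For $L\subseteq\{1,\dots,k-1\}$, obtain $f_L$ from $f$ by setting $x_r=x_k$ for $r\in L$. If $L\neq\emptyset$, then $f_L$ lies in the ideal by induction. Also $\sum_L(-1)^{|L|}f_L=h\prod_{r<k}(x_r-x_k)$ for some $h$. Substitute $X_N$ for $x_k$, and variables among $X_1,\dots,X_{N-1}$ for the others. This shows that the coefficients of $h$ in $x_k$ satisfy the hypothesis for $(k-1,N-1)$. So the sum lies in the ideal, and hence so does $f=f_\emptyset$.
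\end{proof}

\begin{lem}\label{lem:split}
A homomorphism of finitely generated abelian groups, with free target, is split injective if it is injective modulo every prime.
\end{lem}
\begin{proof}
A cyclic summand of the source of order a power of $p$ would give a kernel modulo $p$. So the source is free, and the Smith normal form gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:N}]
Foams with a facet thicker than $N$ have no coloring, so $\mathcal J_N$ vanishes in $\blFoam^N$. Put
\[
\mathfrak j_I=\mathcal J_N\cap\End(1_I),\qquad
\mathfrak a_I=\{f\in\A_I:f(\kappa)=0\text{ for all $N$-colorings $\kappa$ of }I\}.
\]
By Lemma~\ref{lem:disks}, the kernel of $\Diag\to\blFoam^N$ on $\End(1_I)$ lies between $\mathfrak j_I$ and $\mathfrak a_I$. By Lemma~\ref{lem:annular}, it suffices to prove $\mathfrak a_I\subseteq\mathfrak j_I$. If $N\geq k$, then $\mathfrak a_I=0$. Assume $N<k$.

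Let $\mathsf a_1,\dots,\mathsf a_m$ be the blocks of $I$, and put $\pi_l(t)=\prod_{r\in\mathsf a_l}(t-x_r)$. The $\A_I$-algebra $\prod_l\A_I[t]/(\pi_l)$ has the basis $t^s\epsilon_l$, $0\le s<k_l$, where the $\epsilon_l$ are the units of the factors. Let $M$ be the $k\times(N+1)$ matrix expressing $1,t,\dots,t^N$ in this basis. Let $\mathfrak m$ be the homogeneous ideal of its maximal minors. We show that $\mathfrak a_I\subseteq\mathfrak m\subseteq\mathfrak j_I$.

\emph{The inclusion $\mathfrak m\subseteq\mathfrak j_I$.}
By \eqref{eq:wedge}, each weight space of $\Lambda^k(R[t]\epsilon_0\oplus\dots\oplus R[t]\epsilon_m)$ is an algebra $\A_K$. Let $\mathfrak j$ be the sum of the corresponding ideals $\mathfrak j_K$. Encircling a closed diagram by a curve preserves $\mathcal J_N$. So by (R1) and (R2), products and coproducts preserve these ideals. The elementary matrices $\epsilon_l\mapsto\epsilon_l\pm\epsilon_{l'}$ with $|l-l'|=1$ act by signed sums of a coproduct followed by a product. Hence $\mathfrak j$ is stable under $\mathrm{SL}_{m+1}(\ZZ)$.

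Let $\eta$ be a wedge of $k-N-1$ of the basis vectors $t^s\epsilon_l$, $l\geq1$. The element $\epsilon_0\wedge t\epsilon_0\wedge\dots\wedge t^N\epsilon_0\wedge\eta$ lies in $\mathfrak j$, since its first block has size $N+1$. Apply $\epsilon_0\mapsto\epsilon_0+\dots+\epsilon_m$ and take the component of weight $(0,k_1,\dots,k_m)$. On this weight space, \eqref{eq:wedge} is, up to sign, the determinant in the basis $t^s\epsilon_l$. So we obtain, up to sign, the minor of $M$ on the rows not occurring in $\eta$. Every maximal minor arises in this way.

\emph{The inclusion $\mathfrak a_I\subseteq\mathfrak m$ over a field.}
Let $f\in\mathfrak a_I$ and $\Delta=\prod_l\Delta_{\mathsf a_l}$. Then $\Delta f$ satisfies the hypothesis of Lemma~\ref{lem:KL}. The matrix $(x_r^s)_{r\leq k,\,0\le s\leq N}$ is a square matrix times $M$, so its maximal minors lie in $\mathfrak m\A_\emptyset$. Therefore
\[
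\Delta^2f\in\mathfrak m\A_\emptyset\cap\A_I=\mathfrak m,
\]
where the equality holds because $\A_I$ is a direct summand of $\A_\emptyset$. It remains to show that $\Delta^2$ is a nonzerodivisor modulo $\mathfrak m$, which we may assume to be proper.

The ring $\A_I$ is a polynomial ring in $k$ variables, whose geometric points are tuples $(\pi_l)$ of monic polynomials. The ideal $\mathfrak m$ vanishes exactly where their least common multiple has degree at most $N$. There the $\pi_l$ have at most $N$ distinct roots in total, so this locus has dimension at most $N$. Thus $\mathfrak m$ has the largest possible codimension, $k-N$. By Eagon--Northcott \cite{EN}, an ideal of maximal minors of that codimension in a polynomial ring is unmixed (compare \cite{WY} for $I=\emptyset$). So all its associated primes have dimension $N$. Where $\Delta^2$ also vanishes, the least common multiple has a multiple root, hence at most $N-1$ distinct roots. This smaller locus has dimension less than $N$, so $\Delta^2$ lies in no associated prime.

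\emph{Arbitrary rings.}
For $R=\ZZ$, consider the graded map $\A_I/\mathfrak m\to\prod_\kappa\ZZ[X_1,\dots,X_N]$. We have just shown that it is injective modulo every prime. By Lemma~\ref{lem:split} it is split injective in each degree, so it stays injective over any $R$. Thus $\mathfrak a_I\subseteq\mathfrak m$ in general.

Finally, $\mathcal J_N=0$ for $N\geq k$, whereas for $N<k$ it contains the nonzero identity of $1_S$.
\end{proof}

\subsection{Arbitrary foams}
Let $\Foam^N$ have the same objects and 1-morphisms as $\blFoam$. Its 2-morphisms are $R_N$-linear combinations of arbitrary foams in the cube with the prescribed boundary, modulo $N$-equivalence. Put $\Pi(t)=\prod_{p=1}^N(t-X_p)$.

\begin{thm}\label{thm:all}
The 2-category $\Foam^N$ is equivalent to the quotient of $\SSoe$, taken over $R_N$, by the 2-ideal generated by the decorations $\Pi(x_r)$ of facets of thickness $1$. In particular, every foam between bl-webs is $N$-equivalent to an $R_N$-linear combination of bl-foams.
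\end{thm}
\begin{proof}
These decorations vanish under every coloring. So Theorem~\ref{thm:main} over $R_N$ gives a 2-functor from the quotient to $\Foam^N$. By Lemma~\ref{lem:annular}, we need only examine $\End(1_I)$.

The neck-cutting relation \cite{RW1}, \cite[Remark 2.17 and Lemma 2.18]{ETW} writes a cylinder, up to $N$-equivalence, as a combination of pairs of decorated disks with coefficients in $\ZZ[X_1,\dots,X_N]^{\mathfrak S_N}$. Apply it next to each boundary circle, starting from the innermost one, and evaluate the closed foam that remains. This proves surjectivity.

By (R1), the ideal contains every element having a multiple of $\Pi$ as one of its wedge factors. So in the quotient, $\End(1_I)$ is a quotient of the free module $\bigotimes_l\Lambda^{k_l}(R_N[t]/(\Pi))$. Evaluation at all colorings is injective on this module, since the Vandermonde matrix of $X_1,\dots,X_N$ is invertible over $\mathbb K_N$. Lemma~\ref{lem:disks}, whose proof allows coefficients in $R_N$, now gives injectivity.
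\end{proof}

\section{Affine type A}\label{sec:affine}

Let $k\geq2$. The affine symmetric group acts on
\[
\widehat\A=\ZZ[\delta][x_r:r\in\ZZ]/(x_{r+k}-x_r-\delta),
\]
with $s_i$, for $i\in\ZZ/k$, exchanging $x_r$ and $x_{r+1}$ whenever $r\equiv i$. Labels are now the proper subsets of $\ZZ/k$, and decorations are the corresponding invariants. Webs, diagrams and bimodules are defined as before.

In a disk throughout which some gap $g$ is open, a diagram is a diagram of level $k$ over $\ZZ[\delta]$, in the variables $x_{g+1},\dots,x_{g+k}$. Let $\widehat\Diag$ be the $\ZZ$-linear 2-category obtained by imposing planar isotopy, and (R0)--(R5) in all such disks. The maps $\partial$, and hence the images of all generators, do not depend on the choice of $g$. So $\Rep$ is defined on $\widehat\Diag$.

\begin{thm}\label{thm:affine}
The 2-functor $\Rep$ is an equivalence from $\widehat\Diag$ to the 2-category of singular Bott--Samelson bimodules of $\widehat\A$. In particular, in each degree, the spaces of 2-morphisms of $\widehat\Diag$ are free abelian groups whose ranks are the dimensions of the corresponding spaces of bimodule maps over $\QQ$.
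\end{thm}

Let $\mathcal H$ be the Elias--Williamson category over $\ZZ$ for this realization, or for its restriction to a parabolic subgroup. Its objects are words, and it has a functor to bimodules. We use two published results.
\begin{itemize}
\item Each defining relation of $\mathcal H$ involves a set of indices generating a finite group. The morphism spaces of $\mathcal H$ are finitely generated over the polynomial ring, by the double leaves theorem \cite{EW}.
\item Over a field, suppose that a realization has nonzero roots and coroots, and is reflection faithful on every finite parabolic subgroup of rank two. Then the functor to bimodules is faithful. It is also full if the realization is faithful. This is Abe's theorem \cite[Theorem 1.1 and Section 2.2]{Abe}.
\end{itemize}
On a finite parabolic subgroup, our realization is a permutation representation plus a trivial one. So Abe's hypotheses hold over every field, and the realization is faithful over $\QQ$. By Lemma~\ref{lem:split}, the functor from $\mathcal H$ to bimodules over $\ZZ$ is split injective on morphisms in each degree. It is bijective over $\QQ$, so it is fully faithful over $\ZZ$.

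The proof below recovers singular objects from ordinary ones, in the spirit of \cite{E2,Rec}.

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Define a monoidal functor $\Psi$ from $\mathcal H$ to the words in $\widehat\Diag$ as follows. Thicken the dots and the trivalent and four-valent vertices to regions $U_i$. Send a six-valent vertex to the combination of diagrams in its two indices that represents the same bimodule map; this exists by Theorem~\ref{thm:main} on three sheets. Every relation of $\mathcal H$ omits some index $g$, so it holds in $\widehat\Diag$ by Theorem~\ref{thm:main} over $\ZZ[\delta]$. Thus $\Psi$ is well defined, and $\Rep\circ\Psi$ is fully faithful. The functor $\Psi$ sends units and counits of adjunction to bent bands, so it commutes with gluing in the plane.

We show that $\Psi$ is full. Let $F$ be a diagram between words. Labels are proper subsets, so every point has a neighborhood missing some $U_g$. By compactness, we can cut the square into disk cells, transversely to the curves, so that each closed cell misses some $U_g$. By using one thin cell along each boundary interval of a $U_i$, we arrange that the vertices on the boundary of the square have label $\emptyset$.

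Insert nested bubbles around each interior vertex, so that it too has label $\emptyset$. Along each interior edge, use Lemma~\ref{lem:thin}(1) to factor the identity through words. This only closes gaps that were already closed somewhere on that edge, so each cell still misses its $U_g$. In every resulting term, each cell contains a diagram of finite type whose boundary is a word. By Theorem~\ref{thm:main}, and the full faithfulness of $\mathcal H$ for the parabolic subgroup omitting $g$, this diagram is in the image of $\Psi$. Gluing the cells shows that $F$ is in the image of $\Psi$.

Since $\Psi$ is full and $\Rep\circ\Psi$ is fully faithful, $\Rep$ is bijective on morphisms between words. As in the proof of Lemma~\ref{lem:thin}(1), every closed web reduces, after a rotation, to a concatenation of webs $B_K$. Each of these reduces to words, since $K$ is a proper subset. The first paragraph of the proof of Lemma~\ref{lem:annular} now gives bijectivity on all spaces of 2-morphisms.
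\end{proof}

\end{document}
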